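\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{{\bf x}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Log-optimal configurations from mutually unbiased bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all configurations of $d(d+2)$ points on $\Sp^{d-1}$ with minimal logarithmic energy when $d=4^k$, $k\geq 2$. They are exactly the complete systems of real mutually unbiased bases, taken together with their antipodes, such as the Kerdock configurations. The same holds for the Riesz $s$-energy whenever $-2<s\leq 2$. These configurations are not sharp, and only the case $d=16$ was known, through a computer-assisted proof. We also show that the binary Kerdock codes minimize the corresponding energies in Hamming space. The proofs rest on a trace inequality for compressions of commuting matrices and use no computer calculation.
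\end{abstract}

\maketitle

\section{Introduction and main results}

Placing repelling particles on a sphere with the least possible energy is a basic problem of potential theory, discrete geometry and coding theory. Numerical experiments produce many convincing candidates, but few have been proved optimal, especially when the linear programming bound is not attained. In this article we prove the optimality of an infinite family of non-sharp configurations whose size grows quadratically with the dimension.

Let $\omega_N=\{\x_1,\dots,\x_N\}$ be a configuration on the unit sphere $\Sp^{d-1}\subset\R^d$, with repeated points allowed, and put $t_{ij}:=\x_i\cdot\x_j$. The configuration is {\it log-optimal} if it attains
\[
\mathcal P(N,d):=\max_{\omega_N\subset\Sp^{d-1}}\ \prod_{i<j}|\x_i-\x_j|^2 .
\]
This is the case $s=0$ of the problem of minimizing the {\it Riesz $s$-energy}
\[
E_s(\omega_N):=\sum_{i\neq j}f_s(t_{ij}),\qquad
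f_s(t):=\begin{cases}(2-2t)^{-s/2},& s>0,\\ -\frac12\log(2-2t),& s=0,\\ -(2-2t)^{-s/2},& -2<s<0.\end{cases}
\]
The case $s=1$ is Thomson's problem, and $s=-1$ is the problem of Fejes T\'oth on the largest sum of distances.

The logarithmic problem goes back to Whyte \cite{W}. On $\Sp^2$ it is solved for only a few values of $N$; see \cite{A,KY,DLT}, and \cite{KLT} for recent progress. In higher dimensions most solutions come from the theorem of Cohn and Kumar \cite{CK} on {\it sharp configurations}, the spherical $(2m-1)$-designs with $m$ inner products between distinct points. These are {\it universally optimal}: they minimize the energy for every absolutely monotone function of the inner product. Beyond that class, Dragnev \cite{D} found the log-optimal configurations of six points on $\Sp^3$ and seven points on $\Sp^4$. His conjecture for $d+2$ points on $\Sp^{d-1}$ was later proved by Dragnev and Musin \cite{DM}.

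We are concerned with the following configurations.

\begin{definition}
Two orthonormal bases of $\R^d$ are {\it unbiased} if all inner products between them equal $\pm1/\sqrt d$. A configuration $\omega_N$ is an {\it unbiased system} if it consists of the vectors of $N/(2d)$ mutually unbiased bases and their negatives. One always has $N\leq d(d+2)$, and the system is {\it complete} if $N=d(d+2)$.
\end{definition}

Complete unbiased systems exist for every $d=4^k$, by a construction from Kerdock codes \cite{CCKS}. They are $5$-designs with four inner products, and they are not sharp. Their optimality among {\it antipodal} configurations follows from linear programming in projective space \cite{CK}. The difficulty is to exclude the other competitors, and for some potentials this is impossible: the complete system in $\R^4$ is the $24$-cell, which is not universally optimal \cite{CCEK}.

Cohn, de Laat and Leijenhorst \cite{CLL} used exact semidefinite programming to prove universal optimality for $d=16$, and optimality as a packing for $d=16,64,256,1024$. The latest version of \cite{CLL} reports that Cheng has settled the packing problem for the remaining Kerdock configurations. To our knowledge, minimality of the logarithmic energy was not known for any $d>16$.

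For a function $f$ on $[-1,1)$ let
\begin{equation}\label{L}
\LL(f):=N\Big[f(-1)+2(d-1)f(0)+\Big(\frac N2-d\Big)\big(f(d^{-1/2})+f(-d^{-1/2})\big)\Big].
\end{equation}
This is the value of $\sum_{i\ne j}f(t_{ij})$ on an unbiased system of $N$ points, if there is one. Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq16$, $N=d(d+2)$ and $-2<s\leq2$. Then every $\omega_N\subset\Sp^{d-1}$ satisfies
\[
E_s(\omega_N)\geq\LL(f_s),
\]
with equality if and only if $\omega_N$ is a complete unbiased system.
\end{theorem}

\begin{corollary}\label{log}
Let $d=4^k$, $k\geq2$, and $N=d(d+2)$. The log-optimal configurations of $N$ points on $\Sp^{d-1}$ are exactly the complete unbiased systems, and
\begin{equation}\label{product}
\mathcal P(N,d)=2^{N^2/2}\Big(1-\frac1d\Big)^{Nd^2/4}.
\end{equation}
As $k$ varies, the number of pairwise non-congruent log-optimal configurations is not bounded by any polynomial in $N$.
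\end{corollary}

The same proof applies to energy minimization for binary codes, in the sense of Cohn and Zhao \cite{CZ}. For the energy of Kerdock codes, asymptotic optimality was known \cite{BD}.

\begin{theorem}\label{binary}
Let $d\geq16$, $N=d^2$ and $-2<s\leq2$. Then every $\omega_N\subset\{\pm d^{-1/2}\}^d$ satisfies $E_s(\omega_N)\geq\LL(f_s)$, with equality if and only if $\omega_N$ is an unbiased system. In particular, for $d=4^k\geq 16$ the Kerdock code has the largest product of Hamming distances, and the smallest sum of their reciprocals, among all binary codes of length $d$ and size $d^2$.
\end{theorem}

Both theorems come from a statement about rank. Throughout we write
\[
\beta:=\frac1d,\qquad w:=1-\beta,\qquad W(t):=t^2-\beta .
\]
The matrix ${\bf W}:=(W(t_{ij}))$ is the Gram matrix of the traceless symmetric matrices $\x_i\x_i^T-\beta I$. It is therefore positive semidefinite, and its diagonal entries equal $w$. Our hypothesis will be that
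\begin{equation}\label{rankcond}
R:=Nw/2\ \text{ is an integer, and }\ \rank{\bf W}\leq R .
\end{equation}

\begin{theorem}[Rank theorem]\label{rank}
Let $d\geq16$ and $1/2\leq\lambda\leq1$. If $\omega_N\subset\Sp^{d-1}$ satisfies \eqref{rankcond}, then
\begin{equation}\label{rankineq}
\sum_{i\neq j}\frac{W(t_{ij})^2}{1-\lambda t_{ij}}\ \geq\ N\Big(\frac{w^2}{1+\lambda}+2w\beta\Big)=\LL\Big(\frac{W(t)^2}{1-\lambda t}\Big),
\end{equation}
with equality if and only if $\omega_N$ is an unbiased system.
\end{theorem}

To prove this we pair ${\bf W}$ with a matrix supported on its kernel, a device used for projective codes and frame energies by Bukh and Cox \cite{BC} and by Glazyrin and Park \cite{GP}. The projection onto the kernel is not a good enough choice here. We correct it using the compressions to the kernel of the operators of multiplication by the coordinates. The next theorem controls this correction and is the main new ingredient.

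\begin{theorem}[Compression theorem]\label{compression}
Let $d\geq2$, and let $X_1,\dots,X_d$ be commuting real symmetric $N\times N$ matrices with $\sum_kX_k^2=I$. Let $\Pi$ be the orthogonal projection onto a subspace $\K\subset\R^N$, and let $a_k:=\Pi X_k|_{\K}$. Put
\begin{gather*}
B:=\sum_ka_k^2,\qquad e:=2\dim\K-N,\qquad \gamma:=\tr B-e,\\
y:=\sum_k\tr\big((I-B)a_k(I-B)a_k\big).
\end{gather*}
Then $0\preceq B\preceq I$, $\gamma\geq0$, $y\geq0$, and
\begin{equation}\label{compineq}
2\tr B^2\ \geq\ \Big(1+\frac1d\Big)e-\frac23\,\gamma-\frac{4y}{d-1}.
\end{equation}
\end{theorem}

A special case shows why commutativity should give a lower bound for $\tr B^2$ that is linear in $e$, even when $e$ is much smaller than $N$.

\begin{example}
Let $\sqrt d\,X_k$ be the translation by $g_k$ on the group $\mathbb F_2^n$. Let $\K$ consist of the functions supported on a set $Z$ whose complement contains no edge of the Cayley graph. Then $\gamma=0$, and $B$ is multiplication by $\theta(\xi)$, the fraction of neighbors of $\xi$ that lie in $Z$. If $\xi\xi'$ is an edge inside $Z$, then for each $k$ the parallel edge $(\xi+g_k)(\xi'+g_k)$ meets $Z$. Hence $\theta(\xi)+\theta(\xi')\geq1$, and summing over the edges inside $Z$ gives $2\tr B^2\geq\tr B=e$.
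\end{example}

\begin{remark}
Our argument does not cover the $24$-cell, nor exponents $s>2$. In particular it does not decide whether complete unbiased systems are universally optimal for $d>16$.
\end{remark}

Section 2 contains the proofs of Theorems \ref{compression} and \ref{rank}. In Section 3 we prove three lemmas that reduce the Riesz energies to the sum in \eqref{rankineq}. The optimality results are deduced in Section 4.

\section{Proof of the compression and rank theorems}

For two families of matrices $Y=(Y_\iota)$ and $Y'=(Y'_\iota)$ with the same index set we write $\ip{Y}{Y'}:=\sum_\iota\tr(Y_\iota^TY'_\iota)$ and $\|Y\|^2:=\ip YY$. The indices $k,l,m$ run independently from $1$ to $d$.

\begin{proof}[Proof of Theorem \ref{compression}]
With respect to $\R^N=\K\oplus\K^\perp$ write
\begin{equation}\label{blocks}
X_k=\begin{pmatrix}a_k&b_k\\ b_k^T&c_k\end{pmatrix},\qquad\text{so that}\qquad F:=I-B=\sum_kb_kb_k^T .
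\end{equation}
Thus $0\preceq B\preceq I$ and $y=\sum_k\|F^{1/2}a_kF^{1/2}\|^2\geq0$. Define the symmetric matrices
\[
h_k:=\sum_la_la_ka_l,\qquad U_k:=Ba_k+a_kB-a_k,\qquad \varepsilon_k:=h_k-U_k,
\]
the commutators $\Omega_{kl}:=a_ka_l-a_la_k$, and
\begin{equation}\label{S}
S_{mkl}:=a_m\Omega_{kl}+a_k\Omega_{lm}+a_l\Omega_{mk}=\Omega_{kl}a_m+\Omega_{lm}a_k+\Omega_{mk}a_l .
\end{equation}
Both expressions in \eqref{S} equal the alternating sum of the six products of $a_m,a_k,a_l$.

\smallskip
{\it Step 1: $\varepsilon$ and $S$ are controlled by $\gamma$.}
Choose real symmetric matrices $\Gamma_1,\dots,\Gamma_d$ of size $2^d$ with $\Gamma_k\Gamma_l+\Gamma_l\Gamma_k=2\delta_{kl}I$, such that the products $\Gamma_{k_1}\cdots\Gamma_{k_r}$, $k_1<\dots<k_r$, are orthonormal with respect to the normalized trace $\Tr:=2^{-d}\tr$. In terms of Pauli matrices one may take $\Gamma_k=\sigma_3^{\otimes(k-1)}\otimes\sigma_1\otimes I^{\otimes(d-k)}$. Since the $X_k$ commute, the symmetric matrix
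\[
\sum_kX_k\otimes\Gamma_k=\begin{pmatrix}{\bf a}&{\bf b}\\ {\bf b}^T&{\bf c}\end{pmatrix},\qquad {\bf a}=\sum_k a_k\otimes\Gamma_k,
\]
has square $I$. Hence ${\bf a}^2=I-{\bf b}{\bf b}^T$ and ${\bf c}^2=I-{\bf b}^T{\bf b}$. The matrices ${\bf b}{\bf b}^T$ and ${\bf b}^T{\bf b}$ have the same nonzero eigenvalues, so
\begin{equation}\label{index}
\Tr{\bf a}^{2j}-\Tr{\bf c}^{2j}=\dim\K-\dim\K^\perp=e,\qquad j=1,2,3.
\end{equation}
(This is the mechanism behind the trace formulas for the index of a pair of projections \cite{ASS}.) Since $\Tr{\bf a}^2=\tr B$, the case $j=1$ gives $\gamma=\Tr{\bf c}^2\geq0$.

Expanding the cube, we find
\[
{\bf a}^3=\sum_k(Ba_k+a_kB-h_k)\otimes\Gamma_k+\sum_{m<k<l}S_{mkl}\otimes\Gamma_m\Gamma_k\Gamma_l ,
\]
so the coefficient of $\Gamma_k$ in ${\bf a}-{\bf a}^3$ is $\varepsilon_k$. By orthonormality and \eqref{index},
\begin{gather*}
\ip a\varepsilon=\Tr({\bf a}^2-{\bf a}^4)=\Tr({\bf c}^2-{\bf c}^4),\\
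\|\varepsilon\|^2+\tfrac16\|S\|^2=\Tr({\bf a}-{\bf a}^3)^2=\Tr({\bf c}-{\bf c}^3)^2 .
\end{gather*}
As $0\preceq{\bf c}^2\preceq I$, we conclude that
\begin{equation}\label{errors}
0\leq\ip a\varepsilon\leq\gamma,\qquad \|\varepsilon\|^2+\tfrac16\|S\|^2\leq\gamma .
\end{equation}

\smallskip
{\it Step 2: a trace identity.}
Let $A_{mkl}:=a_m\Omega_{kl}+\Omega_{kl}a_m$, and put
\[
z:=\sum_k\tr(Ba_kBa_k),\qquad H:=\sum_k\tr(Ba_kh_k)=\sum_k\tr(Bh_ka_k).
\]
We claim that
\begin{equation}\label{identity}
\|A\|^2=4H-4\|h\|^2+\tfrac23\|S\|^2 .
\end{equation}
Indeed, $\sum_{k,l}\Omega_{kl}\Omega_{kl}^T=2\sum_ka_kBa_k-2\sum_kh_ka_k$ and $\Omega_{kl}^T=-\Omega_{kl}$. Therefore
\begin{equation}\label{squares}
\sum_{m,k,l}\|a_m\Omega_{kl}\|^2=\sum_{m,k,l}\|\Omega_{kl}a_m\|^2=2z-2H .
\end{equation}
By \eqref{S} and the cyclic symmetry of $S$,
\begin{equation}\label{Sthird}
\sum_{m,k,l}\ip{S_{mkl}}{a_m\Omega_{kl}}=\sum_{m,k,l}\ip{S_{mkl}}{\Omega_{kl}a_m}=\tfrac13\|S\|^2 .
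\end{equation}
Next let $V_l:=\sum_ka_k\Omega_{kl}=Ba_l-h_l$. Then
\[
\sum_{m,k,l}\ip{a_k\Omega_{lm}}{\Omega_{kl}a_m}=\sum_{m,k,l}\tr(a_m\Omega_{ml}\,a_k\Omega_{kl})=\sum_l\tr V_l^2=z-2H+\|h\|^2 .
\]
Interchanging $k$ and $l$ shows that $\sum\ip{a_l\Omega_{mk}}{\Omega_{kl}a_m}$ has the same value. Substituting $a_m\Omega_{kl}=S_{mkl}-a_k\Omega_{lm}-a_l\Omega_{mk}$, we obtain
\[
\sum_{m,k,l}\ip{a_m\Omega_{kl}}{\Omega_{kl}a_m}=\tfrac13\|S\|^2-2z+4H-2\|h\|^2 .
\]
Together with \eqref{squares} this proves \eqref{identity}. Since $2H=\ip{U+a}h$ and $h=U+\varepsilon$, the identity can be rewritten as
\begin{equation}\label{identity2}
\tfrac12\|A\|^2=\ip aU+\ip a\varepsilon-\|U\|^2-3\ip U\varepsilon-2\|\varepsilon\|^2+\tfrac13\|S\|^2 .
\end{equation}

\smallskip
{\it Step 3: a lower bound for $\|A\|$.}
Put
\[
J_l:=\sum_mA_{mml}=Ba_l-a_lB,\qquad T_{mkl}:=\delta_{mk}J_l-\delta_{ml}J_k .
\]
Since $A_{mkl}=-A_{mlk}$, we have $\ip AT=2\|J\|^2$. Also $\|T\|^2=2(d-1)\|J\|^2$. The family $S$ is alternating, so $\ip ST=0$, and $\ip AS=\frac23\|S\|^2$ by \eqref{Sthird}. Finally, $a_k-U_k=Fa_k+a_kF$ and $J_k=a_kF-Fa_k$, whence $\|J\|^2=\|U-a\|^2-4y$. Bessel's inequality now gives
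\begin{equation}\label{bessel}
\tfrac12\|A\|^2\geq\frac{\|U-a\|^2-4y}{d-1}+\tfrac29\|S\|^2 .
\end{equation}

\smallskip
{\it Step 4: conclusion.}
Write $U=\beta a+U'$. Since $1/(d-1)=\beta/w$,
\[
\|U\|^2+\frac{\|U-a\|^2}{d-1}=\beta\|a\|^2+\frac{\|U'\|^2}w\geq\beta\tr B+\|U'\|^2 .
\]
Combining this with \eqref{identity2} and \eqref{bessel}, we get
\begin{align*}
\ip aU\geq{}&\beta\tr B+\big(\|U'\|^2+3\ip{U'}\varepsilon+2\|\varepsilon\|^2\big)\\
&+(3\beta-1)\ip a\varepsilon-\tfrac19\|S\|^2-\frac{4y}{d-1}.
\end{align*}
The expression in parentheses on the first line is at least $-\frac14\|\varepsilon\|^2$. By \eqref{errors} we have $(3\beta-1)\ip a\varepsilon\geq-\gamma$ and $\frac14\|\varepsilon\|^2+\frac19\|S\|^2\leq\frac23\gamma$. Since $\ip aU=2\tr B^2-\tr B$, it follows that
\[
2\tr B^2\geq(1+\beta)\tr B-\frac53\,\gamma-\frac{4y}{d-1}.
\]
This implies \eqref{compineq}, because $\tr B=e+\gamma$ and $\gamma\geq0$.
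\end{proof}

We now apply the compression theorem to the kernel of ${\bf W}$.

\begin{proof}[Proof of Theorem \ref{rank}]
Denote the left-hand side of \eqref{rankineq} by $\Sigma$. We may assume that $\Sigma$ is finite, so that $1-\lambda t_{ij}>0$ for $i\neq j$. Let $X_k$ be the diagonal matrix whose $i$-th entry is the $k$-th coordinate of $\x_i$. These matrices commute, and $\sum_kX_k^2=I$. By \eqref{rankcond} we can choose a subspace $\K\subset\ker{\bf W}$ of dimension $\kappa:=N-R$. We keep the notation of Theorem \ref{compression} and its proof. Then
\[
e=\beta N,\qquad 2\kappa=N+e,\qquad \tr B=e+\gamma .
\]
Put
\[
u:=2\tr B^2-(1+\beta)e,\qquad v:=z-\beta e .
\]
Expanding the definition of $y$ gives $y=\tr B-2\tr B^2+z$, that is,
\begin{equation}\label{uvy}
u-v+y=\gamma .
\end{equation}

\smallskip
{\it Step 1: inequalities for $u$ and $v$.}
Take an orthonormal eigenbasis of $B$, with eigenvalues $\theta_i\in[0,1]$, and let $p_{ij}:=\sum_k(a_k)_{ij}^2$ in this basis. Then $p_{ij}=p_{ji}$ and $\sum_jp_{ij}=\theta_i$. In particular, $p_{ij}>0$ implies $\theta_i\theta_j>0$. For such a pair set $\pi=\theta_i\theta_j$ and $\eta=(1-\theta_i)(1-\theta_j)$. We have
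\begin{equation}\label{pointwise}
\pi+2\beta\eta+\beta^2\Big(\frac1{\theta_i}+\frac1{\theta_j}-1\Big)-2\beta=\frac{(1-\eta)(\pi-\beta)^2+\eta\pi^2}{\pi}\geq0 .
\end{equation}
Multiplying by $p_{ij}$ and summing, we obtain
\begin{equation}\label{zbound}
z+2\beta y\geq(2\beta+\beta^2)\tr B-2\beta^2\rank B\geq(2\beta+\beta^2)e-2\beta^2\kappa=\beta e .
\end{equation}
Since $d\geq16$ and $y\geq 0$, inequalities \eqref{compineq} and \eqref{zbound} give
\[
I_1:=u+\tfrac4{15}y+\tfrac23\gamma\geq0,\qquad I_2:=v+\tfrac18y\geq0 .
\]
Let $\Lambda:=(16+15\lambda)/103$, which solves $\frac4{15}(\frac12+\Lambda)+\frac18(\lambda-\Lambda)=\Lambda$. By \eqref{uvy},
\begin{equation}\label{combination}
\frac u2+\lambda v+\frac78\gamma=\Big(\frac12+\Lambda\Big)I_1+(\lambda-\Lambda)I_2+\Big(\frac78-\frac{1+5\Lambda}3\Big)\gamma .
\end{equation}
As $0<\Lambda\leq31/103$, the three coefficients on the right are positive. Hence the left-hand side is nonnegative.

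\smallskip
{\it Step 2: the test matrix.}
Let
\[
\nu:=\frac2{1+\lambda},\qquad \xi:=1+\beta+2\lambda\beta,\qquad \rho:=\frac{\xi}{1+\lambda},
\]
and let $M$ be the symmetric operator equal to $\nu(I+\lambda B)$ on $\K$ and to $0$ on $\K^\perp$. Its entries $M_{ij}$ are taken in the standard basis of $\R^N$. From $\tr(M{\bf W})=0$ we get $\sum_{i\neq j}M_{ij}W(t_{ij})=-w\tr M$. We also have $\sum_{i,j}M_{ij}^2t_{ij}=\sum_k\tr(MX_kMX_k)$. Summing the inequalities
\[
\frac{W(t_{ij})^2}{1-\lambda t_{ij}}\geq-2M_{ij}W(t_{ij})-M_{ij}^2(1-\lambda t_{ij})
\]
over $i\neq j$ therefore gives
\[
\Sigma\geq2w\tr M-\tr M^2+\lambda\sum_k\tr(MX_kMX_k)+(1-\lambda)\sum_iM_{ii}^2 .
\]
Here $\tr M=\nu(\kappa+\lambda\tr B)$, $\ \sum_iM_{ii}^2\geq2\rho\tr M-\rho^2N$, and
\[
\tr M^2-\lambda\sum_k\tr(MX_kMX_k)=\nu^2\big(\kappa+\lambda\tr B-\lambda^2\tr B^2-\lambda^3z\big).
\]
Using $(1-\lambda)\xi=1-\lambda+(1+\lambda)\beta-2\lambda^2\beta$, we find $2w-\nu+2(1-\lambda)\rho=\nu(1-2\lambda^2\beta)$. Consequently
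\[
\Sigma\geq\nu^2\Big[(1-2\lambda^2\beta)(\kappa+\lambda\tr B)+\lambda^2(\tr B^2+\lambda z)\Big]-(1-\lambda)\rho^2N .
\]
Now substitute
\[
\kappa+\lambda\tr B=\frac{N\xi}2+\lambda\gamma,\qquad \tr B^2+\lambda z=\frac{\beta N\xi}2+\frac u2+\lambda v .
\]
The terms that do not involve $u,v,\gamma$ add up to
\[
\frac{N\xi\,\big[2-2\lambda^2\beta-(1-\lambda)\xi\big]}{(1+\lambda)^2}=\frac{N\xi w}{1+\lambda}=N\Big(\frac{w^2}{1+\lambda}+2w\beta\Big).
\]
Hence
\[
\Sigma-N\Big(\frac{w^2}{1+\lambda}+2w\beta\Big)\geq\nu^2\lambda^2\Big(\frac u2+\lambda v+\frac{1-2\lambda^2\beta}\lambda\,\gamma\Big).
\]
Since $(1-2\lambda^2\beta)/\lambda\geq1-2\beta\geq7/8$, inequality \eqref{rankineq} follows from \eqref{combination}.

\smallskip
{\it Step 3: equality forces antipodality.}
Suppose that equality holds in \eqref{rankineq}. Then $I_1=I_2=\gamma=0$. By \eqref{uvy}, $y=v-u=\frac{17}{120}y$, so $y=u=v=0$. Thus both inequalities in \eqref{zbound} are equalities. The second shows that $B$ is invertible. The first shows, by \eqref{pointwise}, that $\{\theta_i,\theta_j\}=\{1,\beta\}$ whenever $p_{ij}>0$. Therefore $\K=\K_1\oplus\K_\beta$, where the summands are the eigenspaces of $B$ for $1$ and $\beta$, and every $a_k$ maps each summand into the other.

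In \eqref{blocks} we have $c_k=0$, because $\sum_k\tr c_k^2=\gamma=0$. Moreover $b_k^T$ vanishes on $\K_1$, because $F$ does. It follows that every $X_k$ maps $\K_\beta$ into $\K_1\oplus\K^\perp$, and $\K_1\oplus\K^\perp$ into $\K_\beta$. The reflection of $\R^N$ in $\K_\beta$ thus anticommutes with every $X_k$. It maps the joint eigenspace of $(X_1,\dots,X_d)$ with eigenvalue $\x$ onto the one with eigenvalue $-\x$. So $\x$ and $-\x$ occur equally often in $\omega_N$, for every $\x\in\Sp^{d-1}$.

\smallskip
{\it Step 4: the antipodal case.}
Write $\omega_N=\{\pm\x_1,\dots,\pm\x_n\}$ with $n=N/2$, and let ${\bf W}_0:=(W(t_{ij}))_{i,j\leq n}$. This positive semidefinite matrix has trace $nw=R$ and rank at most $R$. Hence $\tr{\bf W}_0^2\geq nw$, with equality only if ${\bf W}_0$ is a projection. We have
\[
\Sigma-\frac{Nw^2}{1+\lambda}=4\sum_{\substack{i,j\leq n\\ i\neq j}}\frac{W(t_{ij})^2}{1-\lambda^2t_{ij}^2}\geq4\big(\tr{\bf W}_0^2-nw^2\big)\geq2Nw\beta ,
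\]
and by assumption both inequalities are equalities. So $t_{ij}^2\in\{0,\beta\}$ for distinct $i,j\leq n$, and ${\bf W}_0$ is a projection.

Let $Q$ be the adjacency matrix of the orthogonality graph on $\x_1,\dots,\x_n$. Then $I-{\bf W}_0=\beta(I+Q)$, and so $(I+Q)^2=d(I+Q)$. Every vertex therefore has $d-1$ neighbors, and distinct non-adjacent vertices have no common neighbor. The graph is a disjoint union of complete graphs on $d$ vertices, which means that $\omega_N$ is an unbiased system. Conversely, an unbiased system gives equality by \eqref{L}.
\end{proof}

\section{Three auxiliary results}

The first lemma collects the standard linear programming inequalities that we need.

\begin{lemma}\label{moments}
Suppose that $\omega_N$ satisfies \eqref{rankcond}. If $\varphi$ is one of the polynomials
\[
\pm1,\quad t,\quad W(t),\quad tW(t),\quad W(t)^2,\quad tW(t)^2,
\]
then $\sum_{i\neq j}\varphi(t_{ij})\geq\LL(\varphi)$.
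\end{lemma}

\begin{proof}
For $\varphi=1$ both sides equal $N(N-1)$. For $\varphi=t,\,W,\,tW,\,tW^2$, formula \eqref{L} gives $\LL(\varphi)=-N\varphi(1)$. In these cases the matrix $(\varphi(t_{ij}))$ is positive semidefinite by the Schur product theorem, so the sum of its entries is nonnegative, as required. Finally, $\LL(W^2)=2Nw-Nw^2$, while $\tr{\bf W}^2\geq(Nw)^2/R=2Nw$.
\end{proof}

Next we divide the potential by $W^2$. Put $\sigma:=s/2$. The letter $C$ denotes positive constants depending only on $s$ and $d$.

\begin{lemma}\label{division}
Let $-2<s\leq2$. There are $\alpha_0\in\R$ and $\alpha_1,\alpha_2,\alpha_3\geq0$ such that on $[-1,1]$
\[
f_s(t)=\alpha_0+\alpha_1t+\alpha_2W(t)+\alpha_3tW(t)+W(t)^2r(t),\qquad r(t):=\int\frac{d\mu(\lambda)}{1-\lambda t}.
\]
Here $\mu$ is a positive point mass at $1$ if $s=2$, and otherwise
\[
d\mu(\lambda)=C\lambda^{\sigma+3}(1-\lambda)^{-\sigma}(1-\beta\lambda^2)^{-2}\,d\lambda,\qquad0<\lambda<1 .
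\]
\end{lemma}

\begin{proof}
Since $1-\lambda^2t^2=1-\beta\lambda^2-\lambda^2W(t)$, we have
\begin{equation}\label{resolvent}
\frac{(1-\beta\lambda^2)^2}{1-\lambda t}=(1+\lambda t)\big(1-\beta\lambda^2+\lambda^2W(t)\big)+\frac{\lambda^4W(t)^2}{1-\lambda t}.
\end{equation}
Taking $\lambda=1$ settles the case $s=2$. For $|\sigma|<1$ we have $f_s'(t)=C(1-t)^{-\sigma-1}$, so the coefficient of $t^n$ in $f_s$ is $C\,\Gamma(n+\sigma)/n!$ for all $n\geq1$. By Euler's beta integral,
\[
f_s(t)=f_s(0)+C\int_0^1\Big(\frac1{1-\lambda t}-1\Big)\lambda^{\sigma-1}(1-\lambda)^{-\sigma}\,d\lambda .
\]
This holds for $|t|<1$, and at $t=\pm1$ by monotone convergence, the value $+\infty$ being allowed at $t=1$. Now expand $(1-\lambda t)^{-1}-1$ by \eqref{resolvent}. The coefficients of $1,t,W,tW$ are bounded by constant multiples of $\lambda$, so their integrals converge. The last three are nonnegative.
\end{proof}

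The measure $\mu$ charges small values of $\lambda$, to which Theorem \ref{rank} does not apply. The last lemma replaces it by a single admissible value.

\begin{lemma}\label{minorant}
Let $r$ be as in Lemma \ref{division}. There are $\lambda_0\in[1/2,1]$, $\alpha_4,\alpha_5\geq0$ and $\alpha_6>0$ such that
\[
r(t)\geq\alpha_4+\alpha_5t+\frac{\alpha_6}{1-\lambda_0t},\qquad-1\leq t\leq1,
\]
with equality at $t=-1$ and $t=0$.
\end{lemma}

\begin{proof}
For $s=2$ take $\lambda_0=1$ and $\alpha_4=\alpha_5=0$. Suppose that $s<2$. In terms of the variable $\zeta=1/(1+\lambda)\in(1/2,1)$,
\begin{equation}\label{convex}
\frac{1+\lambda}{\lambda^2}\cdot\frac1{1-\lambda t}=\frac\zeta{(1-\zeta)^2}+\frac t{1-\zeta}+\frac{t^2}{\zeta(1+t)-t}.
\end{equation}
Thus $r(t)$ is the integral of \eqref{convex} against $d\mu'(\lambda):=\lambda^2(1+\lambda)^{-1}d\mu(\lambda)$. Let $|\mu'|$ be the total mass of $\mu'$, and let $\zeta_0=1/(1+\lambda_0)$ be the mean of $\zeta$ with respect to $\mu'$. Define
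\[
\alpha_4:=\int\frac{\zeta\,d\mu'}{(1-\zeta)^2}-\frac{|\mu'|\,\zeta_0}{(1-\zeta_0)^2},\quad
\alpha_5:=\int\frac{d\mu'}{1-\zeta}-\frac{|\mu'|}{1-\zeta_0},\quad
\alpha_6:=|\mu'|\,\frac{1+\lambda_0}{\lambda_0^2}.
\]
The two integrals equal $\int d\mu$ and $\int\lambda\,d\mu$, so they are finite. Their integrands are convex in $\zeta$, so $\alpha_4,\alpha_5\geq0$ by Jensen's inequality. The last term of \eqref{convex} is also convex in $\zeta$, and it is constant when $t=-1$ or $t=0$. Jensen's inequality for that term gives the stated bound and the two equalities.

It remains to check that $\lambda_0\geq1/2$. The density of $\mu'$ is the product of $\lambda^3(1-\lambda)$ and the increasing function
\[
C\,\frac{\lambda^{\sigma+2}}{1+\lambda}\,(1-\lambda)^{-\sigma-1}(1-\beta\lambda^2)^{-2}.
\]
By Chebyshev's integral inequality, the mean of $\lambda$ with respect to $\mu'$ is at least its mean with respect to $\lambda^3(1-\lambda)\,d\lambda$, which is $2/3$. Since $\zeta\leq1-\lambda/2$ for $0\leq\lambda\leq1$, we get $\zeta_0\leq2/3$, that is, $\lambda_0\geq1/2$.
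\end{proof}

\section{An infinite family of log-optimal configurations}

\begin{proof}[Proof of Theorems \ref{main} and \ref{binary}]
We first verify \eqref{rankcond}. In Theorem \ref{main} the matrices $\x_i\x_i^T-\beta I$ lie in the space of traceless symmetric matrices, whose dimension is
\[
\frac{(d+2)(d-1)}2=\frac{Nw}2 .
\]
In Theorem \ref{binary} they lie in the space of symmetric matrices with zero diagonal, whose dimension is $d(d-1)/2=Nw/2$. So \eqref{rankcond} holds for every admissible configuration in both cases.

By Lemmas \ref{division} and \ref{minorant}, the function
\[
g(t):=\alpha_0+\alpha_1t+(\alpha_2+\alpha_3t)W(t)+(\alpha_4+\alpha_5t)W(t)^2+\alpha_6\frac{W(t)^2}{1-\lambda_0t}
\]
satisfies $g\leq f_s$ on $[-1,1]$, with equality at $-1$, $0$ and $\pm d^{-1/2}$. Applying Lemma \ref{moments} to the polynomial terms and Theorem \ref{rank} to the last term, we obtain
\[
E_s(\omega_N)\geq\sum_{i\neq j}g(t_{ij})\geq\LL(g)=\LL(f_s).
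\]
Since $\alpha_6>0$, equality here forces equality in \eqref{rankineq} for $\lambda=\lambda_0$, and then $\omega_N$ is an unbiased system. Conversely, every unbiased system has energy $\LL(f_s)$.

For the last assertion of Theorem \ref{binary}, replace the symbols $0,1$ of a binary code by $\pm d^{-1/2}$. Squared Euclidean distance is then $4/d$ times Hamming distance, and the Kerdock code becomes an unbiased system with $d/2$ bases \cite{CCKS}. The assertion follows from the cases $s=0$ and $s=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{log}]
Complete unbiased systems exist for $d=4^k$ by \cite{CCKS}, so Theorem \ref{main} with $s=0$ shows that they are exactly the log-optimal configurations. In such a system the squared distances from any one point to the others have product
\[
4\cdot2^{2(d-1)}\big(4(1-\beta)\big)^{d^2/2}=2^N(1-\beta)^{d^2/2}.
\]
Raising this to the power $N/2$ gives \eqref{product}. The last assertion follows from the result of Kantor \cite[Section 4]{K} that the number of inequivalent complete sets of mutually unbiased bases in $\R^d$, $d=4^k$, is not bounded by any polynomial in $d$.
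\end{proof}

\begin{thebibliography}{CCEK}

\bibitem[A]{A} N. N. Andreev, {\it An extremal property of the icosahedron}, East J. Approx. {\bf 2} (1996), 459--462.

\bibitem[ASS]{ASS} J. Avron, R. Seiler, and B. Simon, {\it The index of a pair of projections}, J. Funct. Anal. {\bf 120} (1994), 220--237.

\bibitem[BD]{BD} P. Boyvalenkov and D. Danev, {\it Linear programming bounds}, arXiv:1903.02255.

\bibitem[BC]{BC} B. Bukh and C. Cox, {\it Nearly orthogonal vectors and small antipodal spherical codes}, Israel J. Math. {\bf 238} (2020), 359--388.

\bibitem[CCKS]{CCKS} A. R. Calderbank, P. J. Cameron, W. M. Kantor, and J. J. Seidel, {\it $\mathbb Z_4$-Kerdock codes, orthogonal spreads, and extremal Euclidean line-sets}, Proc. London Math. Soc. {\bf 75} (1997), 436--480.

\bibitem[CCEK]{CCEK} H. Cohn, J. H. Conway, N. D. Elkies, and A. Kumar, {\it The $D_4$ root system is not universally optimal}, Experiment. Math. {\bf 16} (2007), 313--320.

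\bibitem[CK]{CK} H. Cohn and A. Kumar, {\it Universally optimal distribution of points on spheres}, J. Amer. Math. Soc. {\bf 20} (2007), 99--148.

\bibitem[CLL]{CLL} H. Cohn, D. de Laat, and N. Leijenhorst, {\it Optimality of spherical codes via exact semidefinite programming bounds}, arXiv:2403.16874.

\bibitem[CZ]{CZ} H. Cohn and Y. Zhao, {\it Energy-minimizing error-correcting codes}, arXiv:1212.1913.

\bibitem[D]{D} P. D. Dragnev, {\it Log-optimal configurations on the sphere}, arXiv:1504.02544.

\bibitem[DLT]{DLT} P. D. Dragnev, D. A. Legg, and D. W. Townsend, {\it Discrete logarithmic energy on the sphere}, Pacific J. Math. {\bf 207} (2002), 345--358.

\bibitem[DM]{DM} P. D. Dragnev and O. R. Musin, {\it Log-optimal $(d+2)$-configurations in $d$-dimensions}, arXiv:1909.09909.

\bibitem[GP]{GP} A. Glazyrin and J. Park, {\it Repeated minimizers of $p$-frame energies}, arXiv:1901.06096.

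\bibitem[K]{K} W. M. Kantor, {\it MUBs inequivalence and affine planes}, arXiv:1104.3370.

\bibitem[KY]{KY} A. V. Kolushov and V. A. Yudin, {\it Extremal dispositions of points on the sphere}, Anal. Math. {\bf 23} (1997), 25--34.

\bibitem[KLT]{KLT} L. Kryvonos, L. Liehr, and M. A. Taylor, {\it Energy minimization for eight points on the sphere}, arXiv:2609.22077.

\bibitem[W]{W} L. L. Whyte, {\it Unique arrangements of points on a sphere}, Amer. Math. Monthly {\bf 59} (1952), 606--611.

\end{thebibliography}

\end{document}
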